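\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\RR}{\mathbf{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Graphical translators over non-convex domains]{Uniqueness of Graphical Translators in $\RR^4$ over Non-Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete translating graph in $\RR^4$ with finite entropy, finite first Betti number and non-convex domain lies over one side of a minimal surface of finite total curvature. We find a sharp spectral condition under which this domain determines the translator. In particular, the simply connected examples form a single one-parameter family.
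\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A hypersurface in $\RR^{n+1}$ is called a {\bf translator} if moving it downward with unit speed produces a mean curvature flow. For the graph of a function $u$ on a connected open set $\Omega\subset\RR^n$, the condition is
\begin{equation}\label{equation}
 Qu:=W\Div\left(\frac{Du}{W}\right)+1=\Delta u-\frac{D^2u(Du,Du)}{W^2}+1=0,
\end{equation}
where $W=\sqrt{1+|Du|^2}$. Solutions of~\eqref{equation} will also be called translators. A solution is {\bf complete} if its graph is complete.

Hoffman, Ilmanen, Mart\'in and White \cite[Theorem~1.1]{HIMW} classified the complete translators for $n=2$. The domain is the plane or a strip of width at least $\pi$, and each strip of width greater than $\pi$ carries exactly one strictly convex translator, up to translation. When $n=3$, the boundary of the domain is a minimal surface, and it need not be flat. In this paper we extend their existence and uniqueness theorem to such domains.

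We first recall the minimal surfaces that will occur. Let $\Sigma\subset\RR^3$ be a connected, complete, embedded, nonflat minimal surface of finite total curvature, for instance a catenoid or a Costa--Hoffman--Meeks surface~\cite{HM}. Write $x=(x',x_3)$ and $r=|x'|$. After a rotation, $\Sigma$ is the union of a compact set and of graphs $g_1<\dots<g_m$ over a region $\{r> R_0\}$, where
\[
 g_j=a_j\log r+b_j+O(1/r),\qquad a_1\le\dots\le a_m,
\]
with the corresponding estimates for derivatives~\cite{Schoen}. Let $\Omega$ be a {\bf side} of $\Sigma$, that is, one of the two components of $\RR^3\setminus\Sigma$. The region between $g_j$ and $g_{j+1}$ is a {\bf gap}. Its {\bf width} $\lim_{r\to\infty}(g_{j+1}-g_j)$ is positive~\cite{LR}, and it is infinite unless $a_j=a_{j+1}$. We set
\begin{align*}
 w&=\text{the least width of a gap in $\Omega$ \quad($w=\infty$ if $\Omega$ contains no gap)},\\
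 \mu&=\text{the largest eigenvalue of $J=\Delta_\Sigma+|A|^2$ on $L^2(\Sigma)$}.
\end{align*}
Then $\mu>0$, and $\mu w^2$ is scale invariant. Our main result is the following.

\begin{theorem}\label{main}
Let $\Omega$ be a side of such a surface $\Sigma$. There is a finite number $s_*\ge\max\{2\sqrt\mu,\pi/w\}$ such that the dilated domain $s\Omega$ carries a complete translator if and only if $s\ge s_*$. For such $s$, let
\[
 \alpha(s)=\tfrac12\left(1-\sqrt{1-4\mu/s^2}\right).
\]
\begin{enumerate}[\upshape (1)]
\item If $\alpha(s)s^2w^2>\pi^2$, then the complete translator on $s\Omega$ is unique up to an additive constant.
\item If $\alpha(s)s^2w^2<\pi^2$ and $s>s_*$, then $s\Omega$ carries uncountably many complete translators, no two of which differ by a constant.
\item Uniqueness holds for every $s\ge s_*$ if and only if $\mu w^2\ge\pi^2$. In particular, it holds whenever the logarithmic growth rates $a_j$ are distinct.
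\end{enumerate}
The complete translators on these domains are precisely the complete translating graphs in $\RR^4$ that have finite entropy, finite first Betti number and non-convex domain.
\end{theorem}

Here finite entropy means that the volume in every ball of radius $\rho$ is at most $C\rho^3$. The uniqueness assertions involve no hypothesis on the growth, symmetry or asymptotics of the translator.

\begin{corollary}\label{catenoid}
Up to rigid motions, the simply connected complete translating graphs in $\RR^4$ with finite entropy and non-convex domain form a single family $u^s$, $s\in[s_*,\infty)$. The domain of $u^s$ is $\{r<s\cosh(x_3/s)\}$, and $u^s$ depends only on $r$ and $|x_3|$.
\end{corollary}

We now describe earlier work. The classification in~\cite{HIMW} relies on the convexity theorem of Spruck and Xiao~\cite{SX} and on results of Wang~\cite{Wang} and Shahriyari~\cite{Shah}. Entire translators are convex for $n\le7$ by work of Chow and Zhu~\cite{CZ} (see also Zhao~\cite{Zhao}), but not for $n\ge8$~\cite{DPW}. Noncollapsed translators were classified by Choi, Haslhofer and Hershkovits in $\RR^4$~\cite{CHH} and by Bamler and Lai in all dimensions~\cite{BL}. Examples over slabs were constructed in \cite{Wang,HIMW,BLT}. All of these results concern convex domains. For the parabolic problem, Mramor and Payne~\cite{MP} constructed ancient mean convex flows out of minimal surfaces such as $\Sigma$. Partial uniqueness results for eternal flows are in \cite{MP,Mramor}.

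The existence assertion in Theorem~\ref{main} is the soft part: as in~\cite{HIMW}, we take limits of solutions with zero boundary values. The main new contributions concern uniqueness. Call a complete translator on $\Omega$ {\bf principal} if it is bounded below on $\{x\in\Omega:\dist(x,\Sigma)\ge\eps\}$ for each $\eps>0$.
\begin{enumerate}
\item We prove that every side $\Omega$ carries at most one principal translator, up to a constant (Theorem~\ref{uniqueness}).
\item We determine when all complete translators are principal (Theorems~\ref{principal} and~\ref{nonuniqueness}).
\end{enumerate}
The threshold has the following interpretation, with $s=1$ and with $z$ denoting height. The instability of $\Sigma$ forces a translator to approach $\Sigma\times\RR$ with exponential rate at least $\alpha$ as $z\to-\infty$. A tilted grim reaper coming in from infinity through a gap of width $w$ approaches the walls like $e^{\pi^2z/w^2}$.

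The idea of comparing one-sided solutions through their leading Jacobi field goes back to Hardt and Simon~\cite{HS}; see~\cite{CCMS} for a parabolic version. Our comparison principle is a weighted form of the flux argument for minimal graphs (cf.~\cite{CK}).

If $\mu w^2<\pi^2$, Theorem~\ref{main} leaves uniqueness undecided for at most two values of $s$, and we do not parametrize the solutions in~(2). We do not know whether any embedded surface of finite total curvature has $\mu w^2<\pi^2$. Convex domains are not treated here.

\section{Preliminaries}

Points of $\RR^4$ are written $(x,z)$. We call $u$ a {\bf subsolution} if $Qu\ge0$, a {\bf supersolution} if $Qu\le0$, and a translator {\bf of speed $c>0$} if $Qu=1-c$. The last condition says that $cu(x/c)$ is a translator on $c\Omega$. When no speed is mentioned, the speed is $1$. A {\bf Dirichlet solution} is a translator on a bounded open set that is continuous up to the boundary and vanishes there. It is nonnegative, and we extend it by $0$.

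The upward normal to the graph $M$ of $u$ is $\nu_u=(-Du,1)/W_u$. If $u$ is a translator, let $\LL=\Delta_M-\langle\ee_4,\nabla\,\cdot\,\rangle$. For a function $\Phi$ on $\RR^4$ we have
\begin{equation}\label{drift}
 \LL\Phi=\tr_{TM}D^2\Phi-\partial_z\Phi .
\end{equation}
Also, $1/W$ is a positive Jacobi field: $(\LL+|A|^2)(1/W)=0$.

Chodosh and Li~\cite{CL} proved that complete, two-sided, stable minimal hypersurfaces immersed in $\RR^4$ are flat. Any blow-up limit of translating graphs has a positive Jacobi field, by the Harnack inequality, and so is stable. The usual point-picking argument therefore gives
\begin{equation}\label{curvature}
 |A|\le C\max\{1,\dist_M(\cdot,\partial M)^{-1}\}
\end{equation}
for every translating graph $M$ in $\RR^4$.

\begin{lemma}\label{vertical}
Suppose that $|Du_i(x_i)|\to\infty$, where each $u_i$ is either a complete translator or a Dirichlet solution with $u_i(x_i)\ge1$. Then a subsequence of the level surfaces $\{u_i=u_i(x_i)\}-x_i$, based at the origin, converges smoothly to a complete, connected, immersed minimal surface $\Gamma$ of bounded curvature. In the complete case, the translated pointed graphs converge to $\Gamma\times\RR$.
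\end{lemma}

\begin{proof}
By~\eqref{curvature}, the graphs have uniformly bounded curvature above height $u_i(x_i)-\frac12$, and they have no boundary there. On a pointed limit, the limit of $1/W$ is a nonnegative Jacobi field with a zero, so it vanishes identically. Thus the limit is vertical, and its horizontal slices are minimal.
\end{proof}

We use the following theorem of Bessa, Jorge and Oliveira-Filho~\cite{BJO} and Rosenberg~\cite{Ros}.

\begin{theorem}\label{halfspace}
Two disjoint, complete, connected, immersed minimal surfaces of bounded curvature in $\RR^3$ are parallel planes. A complete, connected, injectively immersed minimal surface of bounded curvature in $\RR^3$ is proper.
\end{theorem}

\begin{proposition}\label{domain}
Let $u$ be a complete translator on a non-convex domain $\Omega\subset\RR^3$. If the graph has finite entropy and $b_1(\Omega)<\infty$, then $\Omega$ is a side of a connected, complete, embedded, nonflat minimal surface of finite total curvature and of genus at most $b_1(\Omega)$.
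\end{proposition}

\begin{proof}
Let $x_i\in\Omega$ converge to $y\in\partial\Omega$. Then $|Du(x_i)|\to\infty$, since otherwise~\eqref{curvature} would put a ball about $y$ inside $\Omega$. Lemma~\ref{vertical} gives a complete minimal surface of bounded curvature through $y$. It lies in $\partial\Omega$, because $|Du|$ is locally bounded in $\Omega$. Two sheets of such surfaces cannot cross, since each is a smooth limit of surfaces in $\Omega$. Hence sheets that meet coincide. By Theorem~\ref{halfspace}, $\partial\Omega$ is either a union of parallel planes or one connected, nonflat, properly embedded surface $\Sigma$. The first alternative would make $\Omega$ convex.

Pieces of vertical translates of the graph converge to $\Sigma\times\RR$, so $\Sigma$ has quadratic area growth. By the monotonicity formula it has finitely many ends. The intersection form vanishes on the kernel of $H_1(\Sigma;\RR)\to H_1(\overline\Omega;\RR)$, so the genus is at most $b_1(\Omega)$. Finally, a proper minimal surface with finite topology and quadratic area growth has finite total curvature~\cite{Chen}.
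\end{proof}

From now until Section~\ref{classification}, we fix $\Sigma$ and $\Omega$ as in the introduction, with the factor $s$ absorbed into $\Omega$. Let $N$ be the unit normal pointing into $\Omega$, and put
\[
 d=\dist(\cdot,\Sigma),\qquad \Omega_\eps=\{x\in\Omega:d\ge\eps\}.
\]
There is a collar of uniform width in which $x=y+dN(y)$ with $y\in\Sigma$. In the collar, $-Cd\le\Delta d\le0$, since $\Sigma$ is minimal.

Removing a large compact cylinder $\{r\le R_0,\ |x_3|\le C\}$ divides $\Omega$ into {\bf ends}. These are gaps and at most two {\bf outer ends}, which lie above $g_m$ or below $g_1$. By Theorem~\ref{halfspace}, $a_1<0<a_m$. Thus $|x_3|\to\infty$ at infinity in an outer end.

The surface $\Sigma$ is unstable~\cite{FCS} and $|A|\to0$ at infinity. Hence $\mu$ is a positive, simple, isolated eigenvalue of $J$. Its positive eigenfunction $\phi$, normalized by $\int\phi^2=1$, decays exponentially and satisfies $|\nabla\phi|+|\nabla^2\phi|\le C\phi$.

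\begin{lemma}\label{collar}
There are $\eps_0>0$ and $C$ with the following property. Let $x=y+dN(y)$ with $0<d\le\eps_0$. Let $u$ be a complete translator on $\Omega$, or a Dirichlet solution on a subset of $\Omega$ with $u(x)\ge1$. Then a neighborhood of $(x,u(x))$ in the graph is the normal graph of a function $\psi>0$ over a ball of fixed radius in $\Sigma\times\RR$, and
\begin{equation}\label{psi}
 |\nabla\psi|+|\nabla^2\psi|\le C\psi,\qquad |\psi_{zz}-\psi_z+J\psi|\le C\psi^2 .
\end{equation}
In particular, $|\partial_Nu(x)|\ge1/(Cd)$. For a Dirichlet solution, $\max\{u,1\}$ is nondecreasing along the normal segments $0\le d\le\eps_0$.
\end{lemma}

\begin{proof}
An intrinsic ball of small fixed radius in the graph has bounded curvature and lies on one side of $\Sigma\times\RR$. By compactness and the strong maximum principle, it is smoothly close to $\Sigma\times\RR$ if $\eps_0$ is small. Both $\psi$ and $0$ solve the translator equation for normal graphs, whose linearization at $0$ is $\partial_z^2-\partial_z+J$. The Harnack and Schauder estimates give~\eqref{psi}, and $\psi_z\,\partial_Nu=1$ gives the next assertion. Finally, a Dirichlet solution vanishes at the start of a normal segment and has no critical point along it where $u\ge1$.
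\end{proof}

\begin{lemma}\label{decay}
Let $u$ be a complete translator on $\Omega$. Then $\mu\le\frac14$, $u\to-\infty$ at $\Sigma$, and
\begin{equation}\label{normal}
 |\nu_u+(N,0)|\le Cd\qquad\text{where $d\le\eps_0$}.
\end{equation}
The equation $u(y+\psi N(y))=z$ defines $\psi=\psi_u(y,z)\in(0,\eps_0]$ for $z\le u(y+\eps_0N(y))$, and $\psi_z>0$. Let $\alpha\le\frac12$ be the smaller root of $\alpha(1-\alpha)=\mu$. Then for every $\beta<\alpha$, we have $\psi=O(e^{\beta z})$ as $z\to-\infty$, locally uniformly in $y$.
\end{lemma}

\begin{proof}
The collar is connected, so $\partial_Nu$ has one sign in it. Hence $u$ tends to $+\infty$ along all of $\Sigma$, or to $-\infty$ along all of $\Sigma$. Correspondingly, $\psi\to0$ locally uniformly as $z\to+\infty$ or as $z\to-\infty$.

Let $D\subset\Sigma$ be a large smooth compact domain. Let $\mu_D>0$ be the top Dirichlet eigenvalue of $J$ on $D$, with eigenfunction $\phi_D>0$. Put $I(z)=\int_D\psi\phi_D$ and $\omega=I'/I$. Green's formula gives $\int_D\phi_DJ\psi\ge\mu_DI$. By~\eqref{psi}, $\omega$ is bounded and
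\[
 \omega'\le-(\omega^2-\omega+\mu_D)+o(1).
\]
If $u\to+\infty$, then $\omega\le0$, so $\omega'\le-\mu_D/2$ on a half-line, which is impossible. Thus $u\to-\infty$ and $\omega\ge0$, and~\eqref{normal} follows from~\eqref{psi}. Boundedness of $\omega$ also forces $\mu_D\le\frac14$. Hence $\mu=\sup_D\mu_D\le\frac14$.

Given $\beta<\alpha$, choose $D$ with $\beta^2-\beta+\mu_D>0$. If $\omega(z)\le\beta$ for some very negative $z$, then $\omega$ decreases at a definite rate from there on and becomes negative. So $\omega>\beta$ near $-\infty$, and $I=O(e^{\beta z})$. The gradient bound in~\eqref{psi} completes the proof.
\end{proof}

\section{Barriers and a Comparison Principle}

Our barriers are modeled on the tilted grim reapers.

\begin{lemma}\label{barrier}
Fix $a,k,q>0$. Let $g$ be one of the $g_j$ plus a constant, let $t=x_3-g(x')$, and let $|Df|\le q$. On $\{|t|<\pi/2k\}$, the function
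\[
 V=a\log\cos(kt)+f(x')
\]
satisfies $QV=1-\Theta+O(|D^2f|+1/r)$, where $\Theta$ lies between $ak^2$ and $(1+|Df|^2)/a$. If $g$ is a constant, the same holds without the term $1/r$.
\end{lemma}

\begin{proof}
Let $h(t)=a\log\cos kt$ and $P=\mathrm{Id}-DV\otimes DV/W_V^2$. Then
\[
 QV=1+h''P(Dt,Dt)+h'\tr(PD^2t)+\tr(PD^2f).
\]
The matrix $P$ differs by $O(1/(1+|h'|))$ from the projection onto $Dt^\perp$. The level sets of $t$ are minimal, so the third term is $O(|D^2t|)=O(r^{-2})$. Since $Dt=\ee_3+O(1/r)$, the second term is
\[
 h''\,\frac{|Dt|^2+|Dt\wedge Df|^2}{W_V^2}=-\Theta\,(1+O(1/r)),
\]
where
\[
 \Theta=\frac{ak^2(1+|Df|^2)(1+\tan^2kt)}{1+|Df|^2+a^2k^2\tan^2kt}.
\]
This is a monotone function of $\tan^2kt\in[0,\infty]$ with the stated end values.
\end{proof}

Next, let $u$ be a subsolution and $v$ a supersolution on an open set $U$. Let $\tau\in\RR$, let $\eta\ge0$ be Lipschitz, and suppose that $\{u>\max(v,\tau),\ \eta>0\}$ has compact closure in $U$. Test the inequality
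\[
 \Div\left(\frac{Du}{W_u}-\frac{Dv}{W_v}\right)\ge\frac1{W_v}-\frac1{W_u}
\]
against $\eta^2(e^{-\max(v,\tau)}-e^{-u})^+$, and collect the terms containing $\eta^2$. Their coefficient is
\begin{align*}
 &(e^{-u}W_u+e^{-v}W_v)(1-\nu_u\cdot\nu_v)&&\text{on $\{\tau<v<u\}$},\\
 &e^{-u}W_u(1-\nu_u\cdot\nu_v)+e^{-\tau}(W_v^{-1}-W_u^{-1})&&\text{on $\{v\le\tau<u\}$}.
\end{align*}
Therefore
\begin{multline}\label{flux}
 \frac12\int_{\tau<v<u}\eta^2e^{-v}W_v|\nu_u-\nu_v|^2\\
 \le 2\int_{v<u}(e^{-v}-e^{-u})|\nu_u-\nu_v|\,\eta|D\eta|+e^{-\tau}\int_{v\le\tau<u}\frac{\eta^2}{W_u}.
\end{multline}
Suppose that this applies for all $\tau$, that the first integral on the right is finite, and that the last term tends to $0$ as $\tau\to-\infty$. Then the Cauchy--Schwarz inequality gives
\begin{equation}\label{cacc}
 \int_{v<u}\eta^2e^{-v}W_v|\nu_u-\nu_v|^2\le16\int_{v<u}\frac{e^{-v}-e^{-u}}{W_v}|D\eta|^2 .
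\end{equation}
In particular, \eqref{cacc} holds whenever $\{u>v,\ \eta>0\}$ has compact closure in $U$.

If $v$ is a translator on $\Omega$ and $B_\rho$ is any ball of radius $\rho$, integrating the equation gives
\begin{equation}\label{mass}
 \int_{\Omega\cap B_\rho}W_v^{-1}\le\operatorname{area}\,\partial(\Omega\cap B_\rho)\le C\rho^2 .
\end{equation}

\begin{proposition}\label{comparison}
Let $v$ be a translator on $\Omega$, and let $u$ be a subsolution on $\Omega$ that tends to $-\infty$ at $\Sigma$. Put $E_z=\{v\le z<u\}$. Suppose that for some $\sigma>0$ and $z_0$,
\begin{equation}\label{thin}
 \int_{E_z\cap B_\rho}\left(|\nu_u-\nu_v|+W_v^{-1}\right)\le C\rho^2e^{(1+\sigma)z}\qquad(z\le z_0,\ \rho\ge1).
\end{equation}
Then either $u\le v$, or $u-v$ is constant.
\end{proposition}

Note that~\eqref{thin} is automatic if $v$ is bounded below.

\begin{proof}
Let $\eta$ have compact support in $\RR^3$. Then~\eqref{flux} applies for every $\tau$. Since $W_u^{-1}\le W_v^{-1}+|\nu_u-\nu_v|$ and
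\[
 (e^{-v}-e^{-u})^+=\int_\RR e^{-z}\,\mathbf 1_{E_z}\,dz,
\]
hypothesis~\eqref{thin} yields~\eqref{cacc}. The same formula, with~\eqref{thin} for $z\le z_0$ and~\eqref{mass} for $z>z_0$, shows that
\[
 \int_{\Omega\cap B_\rho}(e^{-v}-e^{-u})^+W_v^{-1}\le C\rho^2 .
\]
Thus logarithmic cutoff functions $\eta\to1$ make the right side of~\eqref{cacc} tend to $0$. It follows that $Du=Dv$ on $\{u>v\}$, so $(u-v)^+$ is constant.
\end{proof}

\section{Existence of Complete Translators}

Fix a point $x_0\in\Omega$ and a gap $G\subset\Omega$ of least width. (If there is no gap, let $G=\emptyset$.) For $0\le\delta<\eps_0/2$, $R_0+1<R\le\infty$ and large $\rho<\infty$, let $v_{\delta,R,\rho}$ be the Dirichlet solution on
\[
 \{x\in\Omega: d>\delta,\ |x|<\rho\}\setminus(G\cap\{r\ge R\}).
\]

It exists by Perron's method. Indeed, the Dirichlet problem is solvable on balls~\cite{Serrin}, interior gradient estimates hold~\cite{ES}, $0$ is a subsolution, and a translate of the bowl soliton is an upper bound. Each of the distance functions $t=d-\delta$, $\rho-|x|$, $R-r$ has $\Delta t\le0$ in a collar $\{0\le t\le t_0\}$ of the corresponding face. Hence $\log(\sin(t+\kappa)/\sin\kappa)$ is a supersolution there, and for small $\kappa>0$ it exceeds the upper bound at $t=t_0$. These barriers give the boundary values. With the maximum principle, they also show that $v_{\delta,R,\rho}$ depends continuously on the parameters and increases with the domain.

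\begin{lemma}\label{compactness}
For each compact $K\subset\Omega$ there is a constant $C_K$ such that $|Du|\le C_K$ on $K$ for all complete translators $u$ on $\Omega$, and $|Dv|\le C_K$ on $K\cap\{v\ge1\}$ for all Dirichlet solutions $v$ on subsets of $\Omega$.

Suppose that the $v_i$ are complete translators on $\Omega$, or are such Dirichlet solutions with $v_i(x_0)\to\infty$. Then a subsequence of $v_i-v_i(x_0)$ converges smoothly to a complete translator on $\Omega$.
\end{lemma}

\begin{proof}
If the gradient bound failed, Lemma~\ref{vertical} would give a complete minimal surface of bounded curvature in $\overline\Omega$ that meets $\Omega$. By the strong maximum principle it would be disjoint from $\Sigma$, contrary to Theorem~\ref{halfspace}.

In the Dirichlet case, $\max\{v_i,1\}$ is therefore locally uniformly Lipschitz, and so $v_i\to\infty$ locally uniformly in $\Omega$. In both cases we obtain a limit $u$ on all of $\Omega$. It inherits the bound $|\partial_Nu|\ge1/(Cd)$ from Lemma~\ref{collar}, so its graph is closed in $\RR^4$.
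\end{proof}

If $\delta>0$, or if $R<\infty$ and $G\neq\emptyset$, then $v_{\delta,R,\rho}$ vanishes on a fixed open subset of $\Omega$. By the gradient bound, $v_{\delta,R,\infty}=\lim_{\rho\to\infty}v_{\delta,R,\rho}$ is then finite. It is a nonnegative translator on the union of the domains.

\begin{theorem}\label{existence}
The following are equivalent:
\begin{enumerate}[\upshape (1)]
\item $\Omega$ carries a complete translator.
\item $\Omega$ carries a subsolution that tends to $-\infty$ at $\Sigma$.
\item $v_{\delta,R,\rho}(x_0)\to\infty$ as $(\delta,R,\rho)\to(0,\infty,\infty)$.
\end{enumerate}
The speeds of the complete translators on $\Omega$ form a closed half-line $[c_*,\infty)$, with $c_*\ge2\sqrt\mu$.
\end{theorem}

\begin{proof}
Lemma~\ref{decay} shows that (1) implies (2), and Lemma~\ref{compactness} shows that (3) implies (1). Let $u$ be as in (2). If (3) failed, the Dirichlet solutions would increase to a translator $v\ge0$ on $\Omega$. Proposition~\ref{comparison} would give $u+t\le v$ for every $t\in\RR$, which is absurd.

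A translator of speed $c$ is a subsolution for every larger speed. So the set of speeds is a half-line, if it is not empty. Let $f(d)$ be smooth, equal to $\log d$ near $0$, and constant for $d\ge\eps_0$. Then
\[
 Qf(d)-1=\frac{f''}{1+f'^2}+f'\Delta d
\]
is bounded, so $f(d)$ is a subsolution for all large speeds. Lemma~\ref{decay}, applied to $c\Omega$, shows that every speed $c$ is at least $2\sqrt\mu$. Lemmas~\ref{collar} and~\ref{compactness} hold, with the same proofs, uniformly for speeds in a compact subset of $(0,\infty)$. Hence the half-line is closed.
\end{proof}

\begin{proposition}\label{width}
If $\Omega$ carries a complete translator $u$, then $w\ge\pi$.
\end{proposition}

\begin{proof}
Suppose that $w<\pi$. Take $x_i'\to\infty$, and let $x_i$ maximize $u$ on the segment of $G$ over $x_i'$. Along a subsequence, $G-x_i$ converges to a slab $\{|x_3-t_0|<w/2\}$. If $|Du(x_i)|$ were unbounded, Lemma~\ref{vertical} would give a complete minimal surface of bounded curvature in the closed slab that is tangent to $\ee_3$ at the origin, contrary to Theorem~\ref{halfspace}. So by~\eqref{curvature}, the functions $u_i=u(x_i+\cdot)-u(x_i)$ subconverge near $0$ to a translator $\hat u$.

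Choose $1<k<\pi/w$ and $k^{-2}<a<1$. By Lemma~\ref{barrier}, $V=a\log\cos(k(x_3-t_0))-1$ satisfies $QV<0$. It is bounded in a neighborhood of the closed slab, and $V(0)<\hat u(0)$. Apply~\eqref{cacc} to $u_i$ and $V$ on $G-x_i$, with $\eta=\eta(x')$. Let $i\to\infty$, and then let $\eta\to1$ with $\int_{\RR^2}|D\eta|^2\to0$. We get $D\hat u=DV$ near $0$, which contradicts $QV<0$.
\end{proof}

\section{Principal Translators}

In this section and the next two, we assume that $\Omega$ carries a complete translator. Two slopes play a role:
\[
 p_0=\sqrt{\frac1\alpha-1},\qquad p_w=\sqrt{\frac{w^2}{\pi^2}-1}\in[0,\infty].
\]
The second is the slope of the tilted grim reaper of width $w$. Note that $p_0<p_w$ if and only if $\alpha w^2>\pi^2$.

We begin with a minimum principle that requires no growth hypothesis. The function $\Phi$ used for gaps is a variant of the universal superharmonic function of~\cite{CKMR}.

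\begin{lemma}\label{minimum}
Let $E$ be an end of $\Omega$ and let $p\ge0$. There is a closed ball $K$ with the following property. If $u$ is a translator defined near $X=\overline E\cap\Omega_\eps$, then $u+p|x|$ has the same infimum on $X$ as on $X\cap(K\cup\{d=\eps\})$.
\end{lemma}

\begin{proof}
We first find a function $\Phi(x)$ that tends to $\infty$ at infinity in $\overline E$ and satisfies $\LL\Phi\le0$ outside a fixed compact set. On an outer end, take $\Phi=|x_3|$. On a gap, take
\[
 \Phi=\log r-\frac1r-\frac{x_3^2}{r^2}.
\]
Here $x_3=O(\log r)$. In the cylindrical frame, up to errors $O(r^{-4}\log^2r)$, the diagonal entries of $D^2\Phi$ are
\[
 -r^{-2}-2r^{-3},\qquad r^{-2}+r^{-3},\qquad -2r^{-2}.
\]
The only off-diagonal entry is $\Phi_{r3}=4x_3r^{-3}$, and it changes the eigenvalues by $O(r^{-4}\log^2r)$. For large $r$, the least eigenvalue is thus negative, and the other two have negative sum. By~\eqref{drift}, $\LL\Phi$ is at most that sum.

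Next let $B=e^{\beta(z+p|x|)}$ with $\beta=1/(2+2p^2)$. For large $|x|$,
\[
 \LL B\le\beta B\left(-1+\frac{2p}{|x|}+\beta(1+p^2)\right)<0 .
\]
For $\delta>0$, the function $B+\delta\Phi$ attains its minimum on the graph over $X$. If $K$ is large, it does so over $K\cup\{d=\eps\}$. Now let $\delta\to0$.
\end{proof}

\begin{proposition}\label{linear}
If $u$ is a complete translator on $\Omega$ and $p>p_0$, then $u+p|x|$ is bounded below on each $\Omega_\eps$.
\end{proposition}

\begin{proof}
For each $\delta>0$ there are $\eps_\delta>0$ and $R_\delta$ such that
\begin{equation}\label{sharp}
 |\nabla(\log\psi-z/2)|\le\tfrac12+\delta\qquad\text{wherever $\psi\le\eps_\delta$ and $r\ge R_\delta$}.
\end{equation}
To see this, consider points $(y_i,z_i)$ at which $r\to\infty$ and $\psi\to0$. By~\eqref{psi}, the recentered functions $e^{-(z-z_i)/2}\psi/\psi(y_i,z_i)$ subconverge to a positive solution of $\Delta f=f/4$ on $\RR^3$. Every such solution is an integral of the functions $e^{\theta\cdot X/2}$, $|\theta|=1$, against a positive measure~\cite{CaL}. Hence $|\nabla\log f|\le\frac12$, which proves~\eqref{sharp}.

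For $0<\beta<\alpha$, put
\[
 \xi=\sqrt{\beta(1-\beta)},\qquad \tau=\frac{\frac12-\beta}{\xi},\qquad\text{so that}\quad\sqrt{1+\tau^2}=\frac1{2\xi}.
\]
Since $\xi/\beta\to p_0$ as $\beta\to\alpha$, we can fix $\beta$ and $\delta$ with $\xi+\delta/(2\xi)<\beta p$. Then $\tau<\xi/\beta<p$. It suffices to treat $\eps<\eps_\delta$.

Let $y\in\Sigma$ have $r>R_\delta$. Let $\gamma:[0,\ell]\to\Sigma$ be the unit speed curve over a radial segment that runs from $\{r=R_\delta\}$ to $y$. Then $\ell\le|y|+C$. Put $z=-p\ell-\Lambda$, with $\Lambda$ large, and consider the path
\[
 t\mapsto(\gamma(t),\,z+\tau(\ell-t)).
\]
It starts at height at most $-\Lambda$, and there $\log\psi\le C+\beta(z+\tau\ell)$ by Lemma~\ref{decay}. As long as $\psi\le\eps$, \eqref{sharp} bounds the derivative of $\log\psi$ along the path by the positive number $-\tau/2+(\frac12+\delta)/(2\xi)$. Hence
\[
 \log\psi\le C+\beta z+\ell\left((\beta-\tfrac12)\tau+\frac1{4\xi}+\frac\delta{2\xi}\right)
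 =C+\beta z+\ell\left(\xi+\frac{\delta}{2\xi}\right)\le C-\beta\Lambda .
\]
If $\Lambda$ is large, independently of $y$, it follows that $\psi<\eps$ along the whole path. In particular, $u(y+\eps N(y))>-p\ell-\Lambda$. Thus $u+p|x|$ is bounded below on $\{d=\eps\}$, and Lemma~\ref{minimum} applies.
\end{proof}

\begin{lemma}\label{improve}
Let $E$ be an end of $\Omega$, let $0\le p<p_w$, and let $\eps>0$ be small. There are a constant $C$ and a compact set $K\subset X=\overline E\cap\Omega_{\eps/4}$ with the following property. If $u$ is a translator defined near $X$ and $u+p|x|$ is bounded below on $X$, then
\[
 u\ge\min_Ku-C\qquad\text{on $\overline E\cap\Omega_\eps$}.
\]
\end{lemma}

\begin{proof}
Choose $q>p$ and $a,k$ with $1+q^2<a<k^{-2}<w^2/\pi^2$, and assume that $\eps<w-\pi/k$. Let $g$ be one of the graphs bounding $E$; say that $E$ lies above it. For large $R_1$, the closure of
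\[
 S=\{r>R_1,\ \eps/2<x_3-g<\eps/2+\pi/k\}
\]
lies in $X$. For $\bar x\in S$, define
\[
 V=a\log\sin\bigl(k(x_3-g-\eps/2)\bigr)-q\sqrt{\Lambda^2+|x'-\bar x'|^2}.
\]
By Lemma~\ref{barrier}, $QV>0$ on $S$ if $R_1$ and $\Lambda$ are large, independently of $\bar x$. The function $u-V$ tends to $+\infty$ at the top and bottom of $S$. It also does so at infinity, because $q>p$. Its minimum is therefore attained on $\{r=R_1\}$, where $V\le0$. Thus
\[
 u(\bar x)\ge V(\bar x)+\min_{\overline S\cap\{r=R_1\}}u .
\]
If $\bar x$ is at distance $\eps$ from the graph of $g$, then $V(\bar x)\ge-C$. This proves the desired bound on $\overline E\cap\{d=\eps\}$, for a suitable $K$. Now enlarge $K$ and apply Lemma~\ref{minimum} with slope $0$.
\end{proof}

\begin{theorem}\label{principal}
\begin{enumerate}[\upshape (1)]
\item If $\alpha w^2>\pi^2$, then every complete translator on $\Omega$ is principal.
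\item If $w>\pi$, then $\Omega$ carries a principal translator. It is a limit of functions $v_{\delta,\infty,\rho}-v_{\delta,\infty,\rho}(x_0)$ with $\delta\to0$ and $\rho\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), choose $p\in(p_0,p_w)$ and combine Proposition~\ref{linear} with Lemma~\ref{improve}.

For (2), let $v^\delta=v_{\delta,\infty,\infty}\ge0$. By Theorem~\ref{existence}, $v^\delta(x_0)\to\infty$ as $\delta\to0$. By Lemma~\ref{compactness} and a diagonal argument, $v^\delta-v^\delta(x_0)$ subconverges to a complete translator that is a limit of the stated form. Lemma~\ref{improve} with $p=0$ bounds $v^\delta-v^\delta(x_0)$ below on each $\Omega_\eps$, uniformly for small $\delta$.
\end{proof}

\section{Uniqueness of Principal Translators}

If $v$ is principal, then $\psi_v$ is defined on $\Sigma\times(-\infty,z_0]$ for some $z_0<0$, and $\sup_\Sigma\psi_v(\cdot,z)\to0$ as $z\to-\infty$. We first show that upper bounds over compact subsets of $\Sigma$ extend to all of $\Sigma$.

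\begin{lemma}\label{exterior}
Let $v$ be a principal translator. Let $h$ be either $\psi_v$ or $\psi_v-\psi_u$, where $u$ is a principal translator of speed $c\le1$. Let $\chi(z)$ be $|z|e^{z/2}$, or $e^{\gamma z}$ with $0<\gamma<1$. If $h/\chi$ is bounded above on $K\times(-\infty,z_0]$ for every compact $K\subset\Sigma$, then it is bounded above on $\Sigma\times(-\infty,z_0]$.
\end{lemma}

\begin{proof}
The equation for a normal graph of speed $c$ has the form $\mathcal M(\psi)=c\psi_z$, with $\mathcal M$ independent of $c$. Since $\partial_z\psi_u>0$, subtracting the equations gives a linear elliptic inequality $Ph\ge0$. On $\{r\ge R_1,\ z\le z_1\}$, the coefficients of $P$ are as close as we like to those of $\partial_z^2-\partial_z+\Delta_\Sigma$, provided that $R_1$ and $-z_1$ are large.

Fix $0<\beta<\alpha$. By Lemma~\ref{decay} and~\eqref{psi}, $\psi_v\le Ce^{\beta z+\Lambda r}$ for some $\Lambda>0$. Since $\psi_v$ is bounded, $h\le Ce^{\theta(\beta z+\Lambda r)}$ for each $\theta\in(0,1)$. Put
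\[
 Z=e^{\theta(\beta z/2+2\Lambda r)}.
\]
Choose $\theta$ small, and then $R_1$ and $-z_1$ large. Then $PZ<0$ and $P\chi<0$ on $\{r\ge R_1,\ z\le z_1\}$. Choose $C_1>0$ with $h\le C_1\chi$ on the boundary of this region. The quotient $(h-C_1\chi)/Z$ has nonpositive upper limit at infinity, and it cannot have a positive interior maximum. Hence $h\le C_1\chi$ in the region.
\end{proof}

\begin{proposition}\label{asymptotics}
Let $v$ be a principal translator. There are a constant $\kappa>0$ and a function
\[
 \chi\in\{e^{\alpha z},\,e^{(1-\alpha)z}\}\ \text{ if $\mu<\tfrac14$},\qquad
 \chi\in\{|z|e^{z/2},\,e^{z/2}\}\ \text{ if $\mu=\tfrac14$},
\]
such that $\psi_v(\cdot,z)/\chi(z)\to\kappa\phi$ locally uniformly as $z\to-\infty$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{decay} and~\ref{exterior}, $\sup_\Sigma\psi\le Ce^{\beta z}$ for some $\beta>0$. So by~\eqref{psi}, the positive function $I(z)=\int_\Sigma\psi\phi$ solves
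\[
 I''-I'+(\mu+O(e^{\beta z}))I=0 .
\]
This is an exponentially small perturbation of an equation with constant coefficients. Hence $I/\chi\to\kappa>0$ for one of the listed functions $\chi$. By~\eqref{psi}, $\psi\le C_KI$ over each compact $K$. Lemma~\ref{exterior} then gives $\psi\le C\chi$ on $\Sigma\times(-\infty,z_0]$.

Let $\lambda=\lim_{z\to-\infty}\chi'/\chi$. If $z_i\to-\infty$, then $(\psi/\chi)(y,z+z_i)$ subconverges to a bounded function $j\ge0$ on $\Sigma\times\RR$ with
\[
 j_{zz}+(2\lambda-1)j_z+(J-\mu)j=0,\qquad \int_\Sigma j(\cdot,z)\phi=\kappa .
\]
Outside a compact subset of $\Sigma$ we have $|A|^2-\mu\le-\mu/2$, so the maximum principle gives $j\le C\phi$. By~\eqref{psi}, the first two derivatives of $j$ obey the same bound. Now $j-\kappa\phi$ is orthogonal to $\phi$ for each $z$. Therefore the bounded function $f(z)=\int_\Sigma(j-\kappa\phi)^2$ satisfies
\[
 f''+(2\lambda-1)f'\ge2\sigma f\qquad\text{on $\RR$},
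\]
where $\sigma>0$ is the distance from $\mu$ to the rest of the spectrum of $J$. This forces $f=0$.
\end{proof}

\begin{lemma}\label{order}
Let $v$ be a principal translator, and let $u$ be a principal translator of speed $c\le1$. Suppose that over each compact subset of $\Sigma$ we have $\psi_v<\psi_u$ for all sufficiently negative $z$. Then $u\le v$.
\end{lemma}

\begin{proof}
Choose $\beta>0$ with $\sup_\Sigma\psi_v\le Ce^{\beta z}$, and choose $\gamma\in(1-\beta,1)$. By Lemma~\ref{exterior}, $\psi_v-\psi_u\le Ce^{\gamma z}$ on all of $\Sigma$. For very negative $z$,
\[
 \{v\le z<u\}=\{y+tN(y):\psi_u(y,z)<t\le\psi_v(y,z)\}.
\]
The part of this set in $B_\rho$ has volume at most $C\rho^2e^{\gamma z}$. On it, $|\nu_u-\nu_v|+W_v^{-1}\le Cd\le Ce^{\beta z}$, by~\eqref{normal} and its rescaled version for $u$. Thus~\eqref{thin} holds, and Proposition~\ref{comparison} applies. If $u-v$ is constant, then it is negative by hypothesis.
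\end{proof}

\begin{theorem}[Uniqueness of Principal Translators]\label{uniqueness}
Any two principal translators on $\Omega$ differ by a constant. If $c_*<1$, then a principal translator exists, $\mu<\frac14$, and the function $\chi$ in Proposition~\ref{asymptotics} is $e^{\alpha z}$.
\end{theorem}

\begin{proof}
Let $u$ and $v$ be principal, and note that $\psi_{u+t}(y,z)=\psi_u(y,z-t)$. If $\chi_v=o(\chi_u)$, then Lemma~\ref{order} gives $u+t\le v$ for all $t$, which is impossible. By symmetry, $\chi_u=\chi_v$. After adding a constant to $u$, we also have $\kappa_u=\kappa_v$. Lemma~\ref{order} now gives $u-t\le v$ and $v-t\le u$ for all $t>0$. Hence $u=v$.

Suppose that $c_*<c<1$. Then $\mu\le c_*^2/4<\frac14$, and $cw>\pi$ by Proposition~\ref{width}. By Theorem~\ref{principal}, there are principal translators $v$ of speed $1$ and $u$ of speed $c$. By Proposition~\ref{asymptotics} on $c\Omega$, the decay exponent of $\psi_u$ is a root of $\lambda^2-c\lambda+\mu=0$. Both roots are less than $1-\alpha$. If $\chi_v=e^{(1-\alpha)z}$, Lemma~\ref{order} would again give $u+t\le v$ for all $t$.
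\end{proof}

\section{Non-Uniqueness over Domains with a Narrow Gap}

\begin{theorem}\label{nonuniqueness}
If $c_*<1$ and $\alpha w^2<\pi^2$, then $\Omega$ carries uncountably many complete translators that vanish at $x_0$.
\end{theorem}

\begin{proof}
The hypotheses give $\pi<w<\infty$, $\alpha<\frac12$ and $p_w<p_0$. Fix $p\in(p_w,p_0)$, and then $\beta\in(\alpha,\frac12)$ with $\beta(1+p^2)<1$. We will show that cutting off the gap $G$ produces a translator with $\psi=O(e^{\beta z})$. By Theorem~\ref{uniqueness}, such a translator is not principal.

{\bf Step 1}: A subsolution near $\Sigma$. Both $\mu$ and $(\beta p)^2$ are less than $\beta(1-\beta)$. Hence, for small $\kappa>0$ and some $\sigma>0$, the function
\[
 F(y)=\phi(y)+\kappa\, e^{\beta p\sqrt{1+|y|^2}}
\]
satisfies $JF\le(\beta(1-\beta)-\sigma)F$ on $\Sigma$. (Outside a fixed compact set, each summand satisfies the inequality. On that set, the first summand dominates.) Also $|\nabla F|+|\nabla^2F|\le CF$.

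In the collar, let $V=\beta^{-1}\log(d/F(y))$. Its graph is the normal graph of $\Psi=e^{\beta z}F$, so
\[
 QV=-\frac{\Psi_{zz}-\Psi_z+J\Psi}{\Psi_z}+O(d)\ge\frac\sigma\beta-Cd .
\]
Fix $\eps$ so small that $QV>0$ on $\{0<d\le\eps\}$ and that Lemma~\ref{improve} applies with slope $0$. Note that $V=\beta^{-1}\log d-p|x|+O(1)$.

{\bf Step 2}: The approximating solutions. By Theorem~\ref{existence}, $T_R=v_{0,R,\infty}(x_0)$ tends to $\infty$ as $R\to\infty$. Apply Lemma~\ref{improve} to the ends other than $G$, and use Lemma~\ref{compactness}. This gives $v_{0,R,\infty}-T_R\ge-C$ on $\Omega_\eps\setminus G$, uniformly for large $R$. Choose $\rho=\rho(R)>2R$ so large that $v_{0,R,\rho}\ge v_{0,R,\infty}-1$ on $\{p|x|\le T_R\}\cap\Omega_\eps\setminus G$. Let $U_R$ be the domain of $v_{0,R,\rho}$, and put
\[
 u_R=v_{0,R,\rho}-v_{0,R,\rho}(x_0),\qquad m_R=\min_{\Omega_\eps}\,(u_R+p|x|).
\]
Since $u_R\ge-T_R$ everywhere, we have
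\begin{equation}\label{other-ends}
 u_R+p|x|\ge-C\qquad\text{on $\Omega_\eps\setminus G$}.
\end{equation}
We pass to a sequence $R\to\infty$ along which $u_R$ converges to a complete translator $u^0$.

On $\Omega\setminus U_R$, the function $u_R$ is constant and $|x|\ge R$. This set contains a point of $\Omega_\eps$ with $|x|\le R+1$. Hence $u_R\ge m_R-p|x|-p$ on it. Comparing $u_R$ with $V+m_R-C$ on $U_R\cap\{d<\eps\}$, we obtain
\begin{equation}\label{lower}
 u_R\ge m_R-p|x|+\beta^{-1}\log\min\{d,\eps\}-C\qquad\text{on $\Omega$}.
\end{equation}
If $m_R$ does not tend to $-\infty$, then~\eqref{lower} gives $\psi_{u^0}=O(e^{\beta z})$ over compact sets, as desired.

In the next two steps we suppose that $m_R\to-\infty$ and derive a contradiction. Let $m_R$ be attained at $x_R$. By~\eqref{other-ends}, $x_R$ diverges in $G$. Translate and rotate the coordinates so that $x_R'=0$, the former radial direction at $x_R$ is $\ee_1$, and $G$ converges to $S=\{0<x_3<w\}$. Put $\tilde u_R=u_R-u_R(x_R)$. Then $\tilde u_R\le v_{0,R,\rho}$, and~\eqref{lower} becomes
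\begin{equation}\label{lower-limit}
 \tilde u_R\ge-px_1+\beta^{-1}\log\min\{d,\eps\}-C-o(1),
\end{equation}
where $o(1)\to0$ uniformly on bounded sets.

{\bf Step 3}: $|D\tilde u_R|$ is uniformly bounded on $K\cap\{\tilde u_R\ge1\}$ for each compact $K\subset S$. Suppose not. By Lemma~\ref{vertical} and Theorem~\ref{halfspace}, there are pieces $\Pi_R\subset U_R$ of level sets of $\tilde u_R$ that subconverge, as graphs over larger and larger disks, to a plane $\{x_3=t\}$ with $0<t<w$. Letting $x_1\to-\infty$ in~\eqref{lower-limit}, we see that the value of $\tilde u_R$ on $\Pi_R$ tends to $\infty$. After a reflection, we may assume that $x_R$ lies below $\Pi_R$.

Fix a large $\rho_1$. Let $O_R$ be the part of $\{|x'|<\rho_1,\ x_3>\eps/2\}$ below $\Pi_R$. For large $R$, it contains $x_R$ and its closure lies in $U_R$. By~\eqref{lower-limit}, $\tilde u_R+p|x'|+C_1\ge0$ on $O_R$, with $C_1$ independent of $\rho_1$. On the graph of $\tilde u_R$ over $O_R$, consider
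\[
 h=x_3-\frac\eps2-\delta\left(z+2p\sqrt{64p^2+|x'|^2}+C_1\right).
\]
By~\eqref{drift}, $\LL h\ge\delta/2$. If $\delta>0$ is small, independently of $\rho_1$, then $h>0$ over $x_R$. On the other hand, $h\le0$ where $x_3=\eps/2$. The same holds where $|x'|=\rho_1$, if $\delta p\rho_1>w$, and over $\Pi_R$, if $R$ is large. This contradicts the maximum principle.

{\bf Step 4}: The limit cannot have slope $p$. By Step~3, $\max\{\tilde u_R,1\}$ subconverges locally uniformly on $S$ to a locally Lipschitz function $\hat u$. The convergence is smooth on $\{\hat u>1\}$. By the last assertion of Lemma~\ref{collar}, the $\tilde u_R$ are uniformly bounded above on bounded subsets of $G$, up to the walls.

Choose $q\in(p_w,p)$, and $a,k$ with $w^2/\pi^2<k^{-2}<a<1+q^2$. By Lemma~\ref{barrier}, there is a $\Lambda$ such that
\[
 V^+=a\log\cos\bigl(k(x_3-w/2)\bigr)+q|x'|+C_2
\]
is a supersolution where $|x'|>\Lambda$. It is defined on a slab wider than $S$. Choose $C_2$ so that $V^+\ge2$ in a fixed neighborhood $\{|x_3-w/2|\le w/2+\delta_0\}$ of $\overline S$, and so that $V^+>\tilde u_R$ on $G\cap\{|x'|\le\Lambda+1\}$.

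Let $\eta(x')$ be a cutoff function equal to $1$ for $|x'|\le\rho_1$ and to $0$ for $|x'|\ge\rho_1+1$. Since $\tilde u_R\le0$ on $\partial U_R$, the set $G\cap\{\tilde u_R>V^+,\ \eta>0\}$ has compact closure in $U_R\cap\{|x'|>\Lambda\}$ for large $R$. So~\eqref{cacc} applies, and its right side is at most $C\rho_1e^{-q\rho_1}$. Let $R\to\infty$, and then $\rho_1\to\infty$. We find that $D\hat u=DV^+$ on $\{\hat u>V^+\}$. Thus $(\hat u-V^+)^+$ is constant, and it vanishes where $|x'|\le\Lambda$. Hence $\hat u\le q|x'|+C_2$. But~\eqref{lower-limit} gives $\hat u\ge-px_1-C$ on $\{x_3=w/2\}$, and $p>q$. This contradiction proves that $u^0$ is not principal.

{\bf Step 5}: Intermediate solutions. Let $u^1$ be the principal translator given by Theorem~\ref{principal}(2). Choose $\bar x$ with $u^0(\bar x)\neq u^1(\bar x)$, and let $t$ lie strictly between these two values. For each large $i$, the parameter set $\{\delta\le1/i,\ R\ge i,\ \rho\ge i\}$ is connected. On it, the continuous function $v_{\delta,R,\rho}(\bar x)-v_{\delta,R,\rho}(x_0)$ takes values on both sides of $t$, and so it takes the value $t$. Letting $i\to\infty$, Theorem~\ref{existence} and Lemma~\ref{compactness} give a complete translator $u$ with $u(x_0)=0$ and $u(\bar x)=t$.
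\end{proof}

\section{The Classification Theorem}\label{classification}

\begin{proof}[Proof of Theorem~\ref{main}]
Complete translators on $s\Omega$ correspond to complete translators of speed $s$ on $\Omega$. Dilation by $s$ replaces $\mu$ and $w$ by $\mu/s^2$ and $sw$. Thus the first assertion, with $s_*=c_*$, follows from Theorem~\ref{existence} and Proposition~\ref{width}.

Assertion (1) follows from Theorems~\ref{principal} and~\ref{uniqueness}, and (2) is Theorem~\ref{nonuniqueness}. The function
\[
 s^2\alpha(s)=\frac{2\mu}{1+\sqrt{1-4\mu/s^2}}
\]
decreases strictly to $\mu$ as $s\to\infty$. So if $\mu w^2\ge\pi^2$, then (1) applies for every $s\ge s_*$. If $\mu w^2<\pi^2$, then (2) applies for all large $s$. This proves (3).

One direction of the last assertion is Proposition~\ref{domain}. Conversely, a side $\Omega$ has finite topology. Let $u$ be a complete translator on it, with graph $M$, and let $I$ be an interval of length $2\rho$. The field $\nu_u$, extended to be independent of $z$, has divergence $1/W$. Apply the divergence theorem on $\{z<u\}\cap(B_\rho\times I)$. By~\eqref{mass},
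\[
 \operatorname{vol}\bigl(M\cap(B_\rho\times I)\bigr)\le2\rho\int_{\Omega\cap B_\rho}W^{-1}+C\rho^3\le C\rho^3 .
\]
Thus $M$ has finite entropy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{catenoid}]
By Proposition~\ref{domain}, the boundary of the domain is a nonflat embedded minimal surface of finite total curvature and genus zero. L\'opez and Ros~\cite{LoR} proved that such a surface is a catenoid. Its simply connected side is the one that contains the axis. That side has no gap, so Theorem~\ref{main} gives exactly one translator $u^s$, up to a constant, for each neck radius $s\ge s_*$, and none for $s<s_*$.

By uniqueness, each symmetry of the domain changes $u^s$ by a constant. These constants define a continuous homomorphism from a compact group to $\RR$, so they vanish.
\end{proof}

\end{document}
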